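\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\C{\mathbb C}
\def\G{\mathcal G}\def\F{\mathcal F}\def\Q{\mathcal Q}\def\N{\mathcal N}
\def\1{\mathbf 1}

\begin{document}
\title[NLS in $L^2(\T^2)$]{Parallelogram estimates and the nonlinear Schr\"odinger equation in $L^2(\T^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger equation on the square torus at the critical regularity $L^2$. We show that every solution of positive Sobolev regularity is Lipschitz stable under arbitrary $L^2$ perturbations. It follows that the defocusing equation is globally well-posed on an invariant dense $G_\delta$ subset of $L^2(\T^2)$. The proof rests on a power saving for the number of lattice parallelograms with a vertex on a given line.
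\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\T^2=(\R/2\pi\Z)^2$, with its probability measure. This paper concerns the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\T^2 .
\end{equation}
Smooth solutions conserve the $L^2$ norm, which we write $\|\cdot\|$. In the defocusing case (sign $+$) they are global \cite{BG}, and define a flow $\Phi_t$ on $C^\infty(\T^2)$. The $L^2$ norm is critical for the scaling of the equation. We ask whether $\Phi_t$ is continuous for this norm, and to which data it extends.

\begin{definition}\label{def}
The defocusing problem is globally well-posed in $L^2$ at $u_0\in L^2(\T^2)$ if, whenever smooth data converge to $u_0$ in $L^2$, the corresponding solutions converge in $C([-T,T];L^2)$ for every $T$.
\end{definition}

We first recall the positive results. On $\R^2$ the problem is locally well-posed in $L^2$ (Cazenave--Weissler \cite{CW}), and globally in the defocusing case (Dodson \cite{Do}). On $\T^2$, Bourgain \cite{Bo} obtained local well-posedness in $H^s$ for all $s>0$. Burq, G\'erard and Tzvetkov \cite{BGT} showed that the threshold for uniform well-posedness depends on the surface: it is $1/4$ on the sphere and $0$ on the torus. They singled out the case $s=0$ on the torus as a very difficult open problem. Recently Herr and Kwak \cite{HK1,HK2} found the sharp $L^4$ Strichartz estimate on $\T^2$, which loses a logarithm, and proved that the defocusing problem is globally well-posed in $H^s$ for all $s>0$.

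The results for $s\le0$ are negative. Kishimoto \cite{Ki} showed that the flow is not smooth in $L^2$, and Herr and Kwak \cite{HK2} showed that it is not uniformly continuous on $L^2$ balls. Thus no contraction argument can work in $L^2$. For $s<0$ even continuity fails, for instance at every nonzero constant (Molinet \cite{Mo}). We know of no earlier result which gives the property of Definition \ref{def} at any nonzero datum. Our main results are the following.

\begin{theorem}\label{th1}
Let $s,A,T>0$. There exists $C$ such that, if $u,w$ are smooth solutions of \eqref{nls} on $[-T,T]$, with either sign, and $\sup_t\|w(t)\|_{H^s}\le A$, then
$$\sup_{|t|\le T}\|u(t)-w(t)\|\le C\,\|u(0)-w(0)\| .$$
\end{theorem}

No bound of any kind is assumed on $u$.

\begin{theorem}\label{th2}
In the defocusing case, there is a dense $G_\delta$ set $\G\subset L^2(\T^2)$, containing $H^s$ for every $s>0$, with the following properties.
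\begin{enumerate}
\item The problem is globally well-posed in $L^2$ at every point of $\G$.
\item The resulting extension of $\Phi$ is a continuous flow $\R\times\G\to\G$ for the $L^2$ topology, and it conserves the $L^2$ norm.
\item Its trajectories solve \eqref{nls}: if $\chi_N$ are finitely supported Fourier multipliers, uniformly bounded and tending pointwise to $1$, then $|\chi_Nu|^2\chi_Nu\to i\partial_tu+\Delta u$ in the sense of distributions.
\item For every $u_0\in L^2$, $\Phi_tf\to u_0$ in $L^2$ as $t\to0$ and $f\to u_0$, $f\in\G$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the negative results above, one cannot take $s=0$ in Theorem \ref{th1}, nor replace $L^2$ by a Sobolev space of negative order. The notion of solution in (3) is that of Christ \cite{Ch}. Theorem \ref{th2} settles the critical problem for generic data only: we do not claim that $\G=L^2$. The proof uses the integrality of the spectrum and does not cover irrational tori.
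\end{remark}

The proof has three steps. If $r=u-w$, the derivative of $\|r\|^2$ contains the term $\int|r|^2r\bar w$. We have no Strichartz bound on $r$. Indeed the known estimates compare $r$ to a free wave only for times of order $1/\log N$, where its highest frequency $N$ is arbitrary. We therefore control the time variation of the Fourier coefficients of $r$ only on thin sets, namely finite sets and finite unions of lines. Lines have to be included, because frequencies lying on two parallel lines create a one-dimensional potential, which acts on the low frequencies however large they are. The first step reduces both theorems to a trilinear estimate in a norm built on these sets.

The second step derives this estimate from bounds on the number of frequency interactions. A \emph{parallelogram} is a quadruple of points of $\Z^2$ with $\xi_1+\xi_3=\xi_2+\xi_4$. Its \emph{defect} is the integer $|(\xi_1-\xi_4)\cdot(\xi_3-\xi_4)|$. We call it \emph{oblique} to a line $\ell$ if none of its sides is perpendicular to $\ell$. The argument closes because lines generate no further structure, in the following sense.

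\begin{theorem}\label{th3}
There are absolute constants $c,C>0$ with the following property. Let $d\ge1$, let $S_k\subset\Z^2$ have at most $n_k$ elements, $1\le k\le4$, and assume that $S_4$ lies on a line $\ell$. Then the number of parallelograms in $S_1\times\dots\times S_4$ which have defect $d$ and are oblique to $\ell$ is at most
$$C\,d\;n_4^{-c}\,(n_1n_2n_3n_4)^{1/2}.$$
\end{theorem}

The third step is the proof of Theorem \ref{th3}. It is a result of Elekes--Szab\'o type \cite{ES}. The general theorems in higher dimension \cite{ES,BB,BZ} assume that the sets are in general position, which we cannot do. We argue directly on a family of birational involutions of the plane.

These three steps occupy Sections 2, 3 and 4 respectively. Incidence geometry was brought into this problem by Herr and Kwak \cite{HK1}. Frequency-dependent time intervals are a standard device, see for instance \cite{KT}. The passage from stability on a dense set to generic well-posedness is a classical category argument.

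\section{The nonlinear analysis}
We identify a function $f$ on $\T^2$ with the sequence $f(\xi)$ of its Fourier coefficients. Supports and the cutoffs $\1_E$ refer to $\xi\in\Z^2$. We set
$$\|f\|_*=\sup_{\ell\text{ line}}\|\1_\ell f\|\ \ge\ \|f\|_{\ell^\infty}.$$
Let $U(t)=e^{it\Delta}$. For a function $f$ or a path $c(t)$, we write $Uf$ and $Uc$ for the space-time functions $U(t)f$ and $U(t)c(t)$. We abbreviate $L^p(I\times\T^2)$ to $L^p(I)$. Throughout, $R\ge3$.

\subsection{Linear estimates and function spaces}
We use three known Strichartz estimates. By Herr--Kwak \cite{HK1},
\begin{equation}\label{HK}
\|Uf\|_{L^4(I)}\lesssim\|f\|\quad\text{if }\#\operatorname{supp}f\le R,\quad |I|\le1/\log R .
\end{equation}
By Yang \cite{Ya}, for every $f\in L^2(\T^2)$,
\begin{equation}\label{Yang}
\|Uf\|_{L^q([0,2\pi])}\le C_q\|f\|,\qquad 2\le q<4 .
\end{equation}
By Deng--Fan--Guo--Guo--Luo \cite[Corollary 1.2]{DFGGL}, the analogue of \eqref{Yang} on the circle holds for $2\le q<6$.

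If $f$ is supported on $\{\xi_0+ne:n\in\Z\}$, then $|Uf|$ is the modulus of a free wave on the circle, evaluated at time $|e|^2t$ and position $e\cdot(x-2t\xi_0)$. Hence, if $f$ is supported on $R$ lines and $|I|\le2\pi$,
\begin{equation}\label{line}
\|Uf\|_{L^5(I)}\lesssim R^{1/2}\|f\|,\qquad \|Uf\|_{L^4(I)}\lesssim R^{1/2}|I|^{1/20}\|f\| .
\end{equation}
Interpolating with \eqref{Yang} for $q$ close to $4$, we find for every $\eta>0$ an exponent $p>4$ such that, for the same $f$ and $I$,
\begin{equation}\label{lines}
\|Uf\|_{L^p(I)}\le C_\eta R^\eta\|f\| .
\end{equation}

For a path $c$ in $L^2$, let $[c]_{p,I}=\sup(\sum_j\|c(t_{j+1})-c(t_j)\|^p)^{1/p}$, the supremum being over increasing sequences in $I$. Let $\|c\|_{V^p(I)}=\sup_I\|c\|+[c]_{p,I}$. Suppose that $\|Uf\|_{L^4(I)}\le K\|f\|$ for all $f$ supported in a set $E$. The embedding of $V^3$ in the atomic space $U^4$ \cite[Section 2]{HHK} then gives
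\begin{equation}\label{transf}
\|Uc\|_{L^4(I)}\lesssim K\|c\|_{V^3(I)}\lesssim K\,\big(\sup\nolimits_I\|c\|\big)^{1/3}\|c\|_{V^2(I)}^{2/3}
\end{equation}
for right continuous paths $c$ supported in $E$.

Let $\tau(R)=(\log R)^{-6}$, and let $\varepsilon>0$ be an absolute constant, to be fixed in Section \ref{s33}. Paths defined on $[0,T]$, $T\le1$, are extended to $\R$ by their values at the endpoints.

\begin{definition}
We set $\|c\|_X=\sup_t\|c(t)\|+[c]_Y$, where $[c]_Y$ is the least $K$ such that, for all $R$,
\begin{align}
\|c(t)-c(t')\|_*&\le K|t-t'|^{1/40}&&\text{for all }t,t',\label{Y1}\\
[\1_Ec]_{2,I}&\le K&&\text{if }\#E\le R,\ |I|\le\tau(R),\label{Y2}\\
[\1_Ec]_{2,\R}&\le KR^\varepsilon&&\text{if $E$ lies on $R$ lines.}\label{Y3}
\end{align}
\end{definition}

Bounded Fourier multipliers are bounded on $X$, and
\begin{equation}\label{lip}
[c]_Y\le T^{1/2}\sup_t\|\partial_tc\| .
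\end{equation}
Applying \eqref{lip} on subintervals, we see that the $X$ norm on $[0,T]$ of a $C^1$ path is continuous in $T$, and tends to $\|c(0)\|$ as $T\to0$. Define
$$\N(c_1,c_2,c_3)(t)=\int_0^tU(-t')\big(Uc_1\,\overline{Uc_2}\,Uc_3\big)(t')\,dt' .$$
The following estimate is proved in Section 3.

\begin{theorem}\label{th4}
For $T\le1$ and $c_k\in C([0,T];\ell^1)$,
$$[\N(c_1,c_2,c_3)]_Y\le C\|c_1\|_X\|c_2\|_X\|c_3\|_X .$$
Moreover there is a function $\omega$, with $\omega(0+)=0$, such that $\sup_t\|\N(c_1,c_2,c_3)(t)\|_*\le\omega(\gamma)$ whenever all $\|c_k\|_X\le1$ and $\sup_t\|c_k(t)\|\le\gamma$ for some $k$.
\end{theorem}

In the rest of this section, for a space-time function $v$, we write $\|v\|_X$ and $[v]_Y$ for the corresponding quantities of the path $U(-t)v(t)$.

\subsection{The stability argument}
We prove Theorem \ref{th1}. Negative times are handled by conjugation. Constants may depend on $s$ and $A$. We first work on $[0,T]$ with $T\le1$ small in terms of $s,A$.

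Let $w=\sum_Nw_N$ be the decomposition into sharp dyadic shells $E_N$. Bourgain's local theory \cite{Bo} gives $\|w_N\|_{L^4([0,T])}\le CN^{-s/2}$. In $\1_{E_N}(|w|^2w)$ at least one factor has frequency $\gtrsim N$. So this function is the projection of a function of norm at most $CN^{-s/2}$ in $L^{4/3}([0,T])$. By \eqref{HK}, \eqref{line} and duality,
\begin{equation}\label{wN}
\|U(-t)w_N\|_{V^{4/3}}+\|w_N\|_X\le CN^{-s/3}.
\end{equation}
Young's inequality \cite{Yo} states that $|\int\langle dg,h\rangle|\lesssim[g]_2\|h\|_{V^{4/3}}$, since $\frac12+\frac34>1$. By \eqref{Y2}, $[\1_{E_N}g]_{2,[0,T]}\lesssim\log^6(N+2)\,[g]_Y$. Theorem \ref{th4} therefore yields, for smooth $v_k$ and $t\le T$,
\begin{equation}\label{quad}
\Big|\int_0^t\!\!\int_{\T^2}v_1\bar v_2v_3\,\overline{w_N}\Big|\le CN^{-s/4}\prod_{k=1}^3\|v_k\|_X .
\end{equation}

The difference $r=u-w$ satisfies
\begin{gather*}
(i\partial_t+\Delta)r=\pm\big(2|w|^2r+w^2\bar r+2w|r|^2+\bar wr^2+|r|^2r\big),\\
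\frac d{dt}\|r\|^2=\mp2\operatorname{Im}\int_{\T^2}(r\bar wr+r\bar rr)\,\bar w .
\end{gather*}
Put $y=\|r\|_X$. In the terms containing two factors $w$, split each of them at frequency $N$. The low frequency part is bounded by $CN$ in $L^\infty$, so the terms with two low frequency parts are estimated directly, using \eqref{lip}. For all other terms we use Theorem \ref{th4}, \eqref{wN} and \eqref{quad}. We obtain
\begin{align*}
[r]_Y&\le C(T^{1/2}N^2+N^{-s/4})\,y+Cy^2+Cy^3,\\
\sup_t\|r\|^2&\le\|r(0)\|^2+C(TN^2+N^{-s/4})\,y^2+Cy^3 .
\end{align*}
Choose $N$ large and then $T$ small, in terms of $s,A$. As long as $y\le1$,
$$y\le\|r(0)\|+\tfrac12y+Cy^{3/2}.$$
By continuity in $T$, $y\le4\|r(0)\|$ if $\|r(0)\|$ is small enough in terms of $s,A$. Iterating, we get Theorem \ref{th1} on any given interval when $\|r(0)\|\le\eta_0(s,A,T)$. If $\|r(0)\|>\eta_0$, conservation of the $L^2$ norm gives $\|r(t)\|\le\|r(0)\|+2A\le(1+2A/\eta_0)\|r(0)\|$. \qed

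\medskip
The same method gives a weaker statement near an arbitrary datum.

\begin{proposition}\label{all}
Let $u_0\in L^2$. For every sufficiently small $\rho>0$ there is $T>0$ such that every smooth solution with $\|u(0)-u_0\|\le\rho$ satisfies, on $[0,T]$ and as long as it exists,
$$\|u(t)-u_0\|\le8\rho,\qquad\|u\|_X\le\|u_0\|+1 .$$
\end{proposition}

\begin{proof}
Take a trigonometric polynomial $f$ with $\|f-u_0\|\le\rho$ and $\|f\|\le\|u_0\|$. Put $r=u-Uf$ and $y=\|r\|_X$, and suppose $y\le1$. Note that $\|Uf\|_X=\|f\|$. We expand $|u|^2u$, and use \eqref{lip} for the terms with at least two factors $Uf$ and Theorem \ref{th4} for the others. This gives
$$[r]_Y\le C_fT^{1/2}+C(1+\|u_0\|)y^2,$$
with $C$ absolute. By conservation of $\|u\|$ and \eqref{Y1},
$$\|r(t)\|^2-\|r(0)\|^2=-2\operatorname{Re}\langle U(-t)r(t)-r(0),f\rangle\le C_fT^{1/40}.$$
For small $T$ we get $y\le3\rho+C(1+\|u_0\|)y^2$. Hence $y\le6\rho$ by continuity, if $\rho$ is small in terms of $\|u_0\|$. Finally $\|U(t)f-f\|\le\rho$ for small $T$.
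\end{proof}

\subsection{The flow on a residual set}
We prove Theorem \ref{th2}. Let $O_k$ be the set of points of $L^2$ having a neighborhood in which any two smooth data satisfy $\sup_{|t|\le k}\|\Phi_tf-\Phi_tf'\|\le1/k$. The sets $O_k$ are open and decreasing. Let $\G_0=\bigcap_kO_k$. The problem is globally well-posed at each point of $\G_0$, and the limit solution depends continuously on the datum in $\G_0$, locally uniformly in time.

Let $u_0\in H^s$, $s>0$. By \cite{HK2} it has a global solution $w\in C(\R;H^s)$, which is a locally uniform limit in $H^s$ of smooth solutions. Applying Theorem \ref{th1} to these, we get $\sup_{|t|\le k}\|\Phi_tf-w(t)\|\le C_k\|f-u_0\|$ for all smooth $f$. Thus $H^s\subset\G_0$. Set
$$\G=\{f\in\G_0:\Phi_tf\in\G_0\text{ for all }t\}=\bigcap_k\{f\in\G_0:\Phi_tf\in O_k\text{ for }|t|\le k\}.$$
The sets on the right are open in $\G_0$, by compactness of $[-k,k]$. So $\G$ is a $G_\delta$ containing every $H^s$, $s>0$. If $f\in\G$ and $f_n\to f$ are smooth, then $\Phi_tf_n\to\Phi_tf\in\G_0$, whence $\Phi_{t'}\Phi_tf=\Phi_{t+t'}f$. This proves (1) and (2), and (4) follows from Proposition \ref{all}.

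Statement (3) is local in time. Let $u_n\to u$ be smooth solutions. By Proposition \ref{all}, applied forward and backward, they are bounded in $X$ on a neighborhood of any given time, which we translate to $[0,T]$. Put $c_n=U(-t)u_n$ and $c=U(-t)u$. By compactness, $\sup_{n,t}\|(1-\chi_N)c_n\|\to0$. By the last part of Theorem \ref{th4},
$$\sup_{n,t}\big\|\N(\chi_Nc_n,\chi_Nc_n,\chi_Nc_n)(t)-i(c_n(t)-c_n(0))\big\|_{\ell^\infty}\longrightarrow0\qquad(N\to\infty).$$
Letting $n\to\infty$ at fixed $N$, the same holds for $c$. Differentiating in time gives (3). \qed

\section{From counting estimates to evolution estimates}
In this section we prove Theorem \ref{th4}, assuming Theorem \ref{th3}. For $d\ge0$ set
$$A_d(f_1,f_2,f_3,f_4)=\sum\ \prod_{k=1}^4|f_k(\xi_k)|,$$
the sum being over parallelograms of defect $d$. This form is invariant under cyclic permutations. For nonnegative sequences, it is the sum of the Fourier coefficients at the frequencies $\pm2d$ of $t\mapsto\int Uf_1\overline{Uf_2}Uf_3\overline{Uf_4}\,dx$. So H\"older's inequality, \eqref{Yang} and \eqref{lines} give
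\begin{equation}\label{Alines}
A_d(f_1,f_2,f_3,z)\le C_\eta R^\eta\|f_1\|\|f_2\|\|f_3\|\|z\|\quad\text{if $z$ is supported on $R$ lines.}
\end{equation}

In Sections 3.1 and 3.2, all sequences are nonnegative and of norm at most $1$. Given such an $f$, we rank its entries in decreasing order. For dyadic $n$, the \emph{level} $S_n$ is the set of points of rank in $[n,2n)$. Then
$$\#S_n\le n,\qquad f\le\lambda_nn^{-1/2}\text{ on }S_n,\qquad\lambda_n\le\min(1,n^{1/2}\|f\|_{\ell^\infty}),\qquad\sum_n\lambda_n^2\lesssim1,$$
where $\lambda_n=n^{1/2}\max_{S_n}f$.

The Szemer\'edi--Trotter theorem \cite{ST} bounds the number of incidences between $P$ points and $L$ lines by $C((PL)^{2/3}+P+L)$. It implies that, for $2\le r\le\sqrt n$, a set of at most $n$ points has $O(n^2/r^2)$ incidences with the lines containing at least $r$ of its points.

\subsection{Rectangles}
Given a direction $e$, we view $f$ as a matrix $F_e$. Its rows are the lines parallel to $e$, its columns are the perpendicular lines, and its entries are the values of $f$ at the intersections. We use the operator norm, the Hilbert--Schmidt norm and the Schatten norm $\|F\|_{\mathfrak S^4}=\|F^*F\|_{HS}^{1/2}\le\|F\|_{op}^{1/2}\|F\|_{HS}^{1/2}$. For a set $\F$ of directions, let $\Pi_\F$ be the projection on the nonzero spatial frequencies whose direction lies in $\F$. The next proof adapts the classification of points by rich lines used in \cite{HK1}.

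\begin{lemma}\label{dir}
If $\#\F\le M$, $M\ge3$, then $B(f,g):=\|\Pi_\F(Uf\,\overline{Ug})\|^2_{L^2(\T^3)}\lesssim(\log M)^6$.
\end{lemma}

\begin{proof}
We may assume that $\F$ is stable under rotation by $\pi/2$. We have
$$B(f,g)=\sum f(\xi+w)g(\xi)f(\xi'+w)g(\xi'),$$
where $w\ne0$ has direction in $\F$ and $(\xi-\xi')\cdot w=0$. The terms with $\xi=\xi'$ contribute at most $1$. The others contribute at most $\langle\Pi_\F|Uf|^2,\Pi_\F|Ug|^2\rangle$. Hence $B(f,g)\le1+B(f,f)^{1/2}B(g,g)^{1/2}$. It therefore suffices to bound $B(f,f)$ when $f$ consists only of levels $n<4M^2$, or only of levels $n\ge4M^2$. The first case follows from \eqref{HK}.

In the second case, $B(f,f)\le\|\mathbf F\|_{\mathfrak S^4}^4$, where $\mathbf F=\bigoplus_{e\in\F}F_e$. Define the richness of an entry $(\xi,e)$, $\xi\in S_n$, as the larger of the numbers of points of $S_n$ in its row and in its column. At level $n$ there are $O(n)$ entries of richness at least $\sqrt n$. Taken over all levels, these entries form a matrix of Hilbert--Schmidt norm $O(1)$. Let $\mathbf N_n=\bigoplus_eN_{n,e}$ be the remaining part of level $n$.

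For $\sqrt n/M\le r\le\sqrt n$, the entries of richness in $[r,2r)$ form a matrix with
$$\|\cdot\|_{op}\lesssim\lambda_nr/\sqrt n,\qquad\|\cdot\|_{HS}\lesssim\lambda_n\sqrt n/r,$$
by Schur's test and by Szemer\'edi--Trotter. Those of richness less than $\sqrt n/M$ give $\|\cdot\|_{op}\le\lambda_n/M$ and $\|\cdot\|_{HS}\lesssim\lambda_n\sqrt M$. Thus $\|\mathbf N_n\|_{\mathfrak S^4}\lesssim\lambda_n\log M$.

Now let $n\le n'$ and $\eta=(n/n')^{1/4}$. The rows of $N_{n,e}$ with at most $\eta\sqrt n$ entries form a matrix of operator norm at most $\eta^{1/2}\lambda_n$. There are at most $\sqrt n/\eta$ other rows, and the restriction of $N_{n',e}$ to them has Hilbert--Schmidt norm at most $\eta^{1/2}\lambda_{n'}$. So $\|N_{n,e}^*N_{n',e}\|_{HS}\le2\eta^{1/2}\lambda_n\lambda_{n'}$, and
$$\Big\|\sum_n\mathbf N_n\Big\|_{\mathfrak S^4}^2\lesssim\sum_{n\le n'}\lambda_n\lambda_{n'}\min\big(\log^2M,\ M^{1/2}(n/n')^{1/8}\big)\lesssim\log^3M .\qedhere$$
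\end{proof}

\begin{lemma}\label{res}
If $\#\operatorname{supp}z\le R$, then $A_0(f_1,f_2,f_3,z)\lesssim(\log R)^6$.
\end{lemma}

\begin{proof}
We may assume that $R$ is a large integer. Rectangles with a zero side contribute at most $2$. Let $f$ be the part of $f_2$ with entries at most $R^{-3}$. For any set $\F$ of $R^5$ directions, separating the terms $w=0$ gives
$$\sum_{e\in\F}\|F_e\|_{\mathfrak S^4}^4\le B(f,f)+1+R^5\sum_\xi f(\xi)^4\lesssim\log^6R .$$
So fewer than $R^5$ directions satisfy $\|F_e\|_{op}>1/R$. Let now $\F$ consist of these directions, of those joining a point of $\operatorname{supp}z$ to a point where $f_1$ or $f_3$ exceeds $R^{-7}$, and of their perpendiculars. The rectangles with sides in $\F$ contribute at most $\langle\Pi_\F(Uf_1\overline{Uz}),\Pi_\F(Uf_2\overline{Uf_3})\rangle\lesssim\log^6R$. For the remaining ones we may assume $f_1,f_3\le R^{-7}$.

Consider first the part $f$ of $f_2$. For fixed $\xi_4$ and $e\notin\F$, the sum over $\xi_1,\xi_3$ is at most $R^{-1}$ times the norms of $f_1$ and $f_3$ on two perpendicular lines through $\xi_4$, with $\xi_4$ removed. These punctured lines are disjoint as $e$ varies. So the total is at most $R^{-1}\sum z(\xi_4)\le1$.

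The sequence $f_2-f$ has at most $R^6$ nonzero entries. They give at most $R^7$ circles $\Gamma$ with diameter $[\xi_2,\xi_4]$, and $\xi_1,\xi_3$ are antipodal on $\Gamma$. By Cauchy--Schwarz on each circle, the contribution is at most $\sum_\Gamma\|\1_\Gamma f_1\|\|\1_\Gamma f_3\|$. Each circle meets the others in at most $2R^7$ points, so $\sum_\Gamma\|\1_\Gamma f_k\|^2\le3$ for $k=1,3$.
\end{proof}

\subsection{Parallelograms of nonzero defect}
Let $d\ge1$. A side of a parallelogram of defect $d$ is a primitive vector multiplied by a divisor of $d$. Hence
\begin{equation}\label{sides}
\text{at most $2d$ vectors of a given direction can occur as a side.}
\end{equation}
Next let $\#S_k\le n_k$, $k=1,2,3$, and let $a\le b\le n$ be the three numbers $n_k$ in increasing order. For fixed $\xi_4$, the number of parallelograms of defect $d$ with $\xi_k\in S_k$ is
\begin{equation}\label{point}
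\lesssim(ab)^{2/3}+b\lesssim\Big(\frac b{an}\Big)^{1/6}(abn)^{1/2}.
\end{equation}
Indeed, take $\xi_4=0$ and fix the sign of the scalar product. Any two of $\xi_1,\xi_2,\xi_3$ determine the third. Given $\xi_1$, the points $\xi_3$ and $\xi_2$ lie on the lines $\xi\cdot\xi_1=\pm d$ and $\xi\cdot\xi_1=\pm d+|\xi_1|^2$. In each family, a line comes from at most two values of $\xi_1$. The same holds with $1$ and $3$ exchanged. So Szemer\'edi--Trotter applies to every pair of the sets $S_k$.

\begin{lemma}\label{obl}
There is $\kappa_0\in(0,1/2]$ such that, if $z$ is supported on a line $\ell$ and $\|z\|_{\ell^\infty}\le\rho\le1$, the parallelograms oblique to $\ell$ contribute $O(d\rho^{\kappa_0})$ to $A_d(f_1,f_2,f_3,z)$.
\end{lemma}

\begin{proof}
Decompose the four sequences into levels, and let $m$ be the level of $z$. Let $\theta$ be the number of oblique parallelograms in given levels, divided by $(mabn)^{1/2}$. Theorem \ref{th3} gives $\theta\lesssim dm^{-c}$, where we may take $c\le1/4$. From \eqref{point}, $\theta\lesssim m^{1/2}(b/an)^{1/6}$. The geometric mean with weights $1-c$ and $c$ gives
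$$\theta\lesssim d\,m^{-c/4}a^{-c/6}(b/n)^{c/6}.$$
We sum over $b\le n$ using the square summability of the $\lambda$'s, and then over $a$. What remains is $d\sum_m\min(1,m^{1/2}\rho)\,m^{-c/4}\lesssim d\rho^{c/2}$.
\end{proof}

The next two lemmas give a gain when one of the sequences is small on every line. In the first, that sequence is itself carried by few lines.

\begin{lemma}\label{diffuse}
Let $b$ be supported on $M\ge3$ lines, with $\|b\|_*\le\delta$ and $\|b\|_{\ell^\infty}\le\rho\le1$. Then
$$A_d(f_1,f_2,f_3,b)\lesssim d\,(\delta+M\rho^{\kappa_0})\log^3M .$$
\end{lemma}

\begin{proof}
Write $b=\sum b_\ell$, with $b_\ell$ supported on $\ell$. By Lemma \ref{obl} and symmetry, we need only consider, for each $\ell$, the parallelograms with $\xi_1-\xi_4\perp\ell$. Then $\xi_1-\xi_4=w_\ell:=\alpha\nu_\ell$, where $\nu_\ell$ is a primitive normal vector depending only on the direction of $\ell$, and $\alpha$ divides $d$. Fix $\alpha$ and the sign of the scalar product; there are $O(d)$ choices. Then $\xi_3$ lies on a line $\ell'$ parallel to $\ell$, and $\ell\mapsto\ell'$ is injective. The contribution is $\sum_\ell u_\ell v_\ell$, where
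$$u_\ell=\sum_\xi b_\ell(\xi)f_1(\xi+w_\ell),\qquad v_\ell=\sum_{\xi\in\ell'}f_3(\xi)f_2(\xi+w_\ell).$$
The $v_\ell$ are space-time Fourier coefficients of $Uf_2\overline{Uf_3}$ at distinct frequencies. So $\sum v_\ell^2\lesssim\log^6M$ by Lemma \ref{dir}. The lines $\ell+w_\ell$ are distinct. Each has at most $M$ points in common with the others, and these points contribute at most $\rho M^{1/2}$ to $u_\ell$. The remaining parts of the lines are disjoint. Hence $\sum u_\ell^2\lesssim\rho^2M^2+\delta^2$.
\end{proof}

In the second, another sequence is carried by a line. Circles now prevent a gain, but their contribution is summable over all defects.

\begin{lemma}\label{light}
There is $\kappa\in(0,\kappa_0]$ with the following property. Given $g_1,g_2,g_3$, there is a set $\mathcal C$ of parallelograms such that:
\begin{enumerate}
\item for every $z$, $\sum_{\mathcal C}g_1(\xi_1)g_2(\xi_2)g_3(\xi_3)z(\xi_4)\le\|g_1\|\|g_2\|\|g_3\|\|z\|$;
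\item if $f_k\le g_k$, $\min_k\|f_k\|_*\le\delta\le1$, $z$ is supported on a line and $d\ge1$, then the parallelograms outside $\mathcal C$ contribute $O(d\delta^\kappa)$ to $A_d(f_1,f_2,f_3,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\Z^2$ the measure $g_1^2+g_3^2$. Choose circles $\Gamma_1,\Gamma_2,\dots$ successively, so that $G_j=\Gamma_j\setminus\bigcup_{i<j}\Gamma_i$ has at least half of the largest possible measure. Then every circle has measure $O(1/j)$ outside $\Gamma_1\cup\dots\cup\Gamma_j$. Let $\mathcal C$ be the set of parallelograms such that, for some $j$, $\xi_1$ and $\xi_3$ lie in $G_j$ and are antipodal on $\Gamma_j$. For given $j$ the sum $\xi_2+\xi_4$ is fixed. As the $G_j$ are disjoint, (1) follows from Cauchy--Schwarz.

For (2), suppose first that $z$ is supported at a single point $\xi_4$. Let $K\ge1$. By \eqref{point}, the terms where all three $f_k$ are at levels $n\ge K$ contribute $O(K^{-1/6})$. In the other terms some $\xi_k$ belongs to a set of $O(K)$ points, and we fix it.

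If $\xi_1$ or $\xi_3$ is fixed, the two other vertices move together on two lines, and the sum is at most $\prod\|f_k\|_*\le\delta$. Suppose that $\xi_2$ is fixed. If $\|f_2\|_*\le\delta$, the sum is again at most $\delta$. Otherwise each product $f_1(\xi_1)f_3(\xi_3)$ is at most $\delta$. The points $\xi_1,\xi_3$ are antipodal on one of the two circles $\Gamma:(\xi-\xi_4)\cdot(\xi_2-\xi)=\pm d$, which may reduce to a point. For any $j$, there are $O(j)$ antipodal pairs meeting a circle $\Gamma_i\ne\Gamma$, $i\le j$. Any other pair either gives a parallelogram of $\mathcal C$ or lies outside $\Gamma_1\cup\dots\cup\Gamma_j$. So the sum is $O(j\delta+1/j)$, which is $O(\delta^{1/2})$ for a suitable $j$. Altogether a single point $\xi_4$ gives $O(K^{-1/6}+K\delta^{1/2})=O(\delta^{1/14})$, with $K=\delta^{-3/7}$.

Now let $z$ be supported on $\ell$, and put $\rho=\delta^{1/56}$. The entries of $z$ larger than $\rho$ contribute $O(\rho^{-2}\delta^{1/14})$. For the others, the oblique parallelograms contribute $O(d\rho^{\kappa_0})$. By \eqref{sides}, the non-oblique ones form $O(d)$ families. In each family the four vertices lie on four fixed lines parallel to $\ell$, and the sum factors into two scalar products, as in the previous proof. It is thus at most $\|z\|\prod\|f_k\|_*\le\delta$. We can take $\kappa=\kappa_0/56$.
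\end{proof}

\subsection{The trilinear estimate}\label{s33}
We fix $\varepsilon=10^{-7}\kappa$ and prove Theorem \ref{th4}. Assume $\|c_k\|_X\le1$, and put $g=\N(c_1,c_2,c_3)$.

Let $E$ be contained in $R$ lines and let $\tau=\tau(R)$. Let $L\ge1$ be such that, for all $z$ supported in $E$ and all $f_k$, of norm at most $1$,
\begin{equation}\label{L}
\sup_{|I|\le\tau}\|Uz\|_{L^4(I)}\le L,\qquad\tau A_0(f_1,f_2,f_3,z)\le L .
\end{equation}
We shall show that
\begin{equation}\label{goal}
[\1_Eg]_{2,I}\lesssim L\qquad\text{for every }I\subset[0,T]\text{ with }|I|\le\tau .
\end{equation}
If $\#E\le R$, we can take $L\lesssim1$ by \eqref{HK} and Lemma \ref{res}. This gives \eqref{Y2} for $g$. In general we can take $L\lesssim R^{\varepsilon/2}$ by \eqref{lines} and \eqref{Alines}. Summing over $O(\log^6R)$ intervals then gives \eqref{Y3}.

For $z$ as above and a triple $f=(f_1,f_2,f_3)$, put
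$$\Q(t;f)=\int_{\T^2}U(t)f_1\,\overline{U(t)f_2}\,U(t)f_3\,\overline{U(t)z}\,dx .$$
The scalar product with $z$ of the increment of $g$ over an interval $J\subset I$ is $\int_J\Q(t;c(t))\,dt$, where $c=(c_1,c_2,c_3)$.

\medskip\noindent\emph{Step 1: a decomposition independent of time.}
There are increasing sets $\Lambda_0=\emptyset,\Lambda_1,\dots$, with $\Lambda_i$ a union of $O(2^{42i})$ lines, such that
$$\|\1_{\Lambda_i^c}c_k(t)\|_*\le2^{-i}\quad\text{for all }t,k .$$
To see this, let $\delta=2^{-i}$ and take times spaced by $(\delta/2)^{40}$. At each of them, remove one after the other the lines on which what is left of $c_k$ has norm greater than $\delta/2$. This stops after $O(\delta^{-2})$ steps, and \eqref{Y1} takes care of the other times.

Put $B=80/\kappa$ and $\rho=R^{-43B/\kappa}$. In the same way we find a set $H$ of $O(\rho^{-42})$ points outside which $|c_k(t,\xi)|\le\rho$ for all $t,k$.

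Let $c^i=\1_{H\cup\Lambda_i}c$ and $K_i=2^{42\varepsilon i}$. Since $\log\#H\lesssim\log R$, estimates \eqref{Y2}, \eqref{Y3}, \eqref{HK} and \eqref{lines} show that, on any interval $I'$ of length at most $\tau$,
\begin{equation}\label{Ki}
\|c^i_k\|_{V^2(I')}\lesssim K_i,\qquad\|Uf\|_{L^4(I')}\lesssim K_i\|f\|\quad\text{if }\operatorname{supp}f\subset H\cup\Lambda_i .
\end{equation}
As $c^i\to c$ in $C([0,T];\ell^1)$, we can write
$$\Q(t;c(t))=\Q(t;c^0(t))+\sum_{i\ge0}\sum_{l=1}^3\Q(t;f^{i,l}(t)).$$
Here the $k$th component of $f^{i,l}$ is $c_k^{i+1}$ if $k<l$, is $b:=c_l^{i+1}-c_l^i$ if $k=l$, and is $c_k^i$ if $k>l$. These terms involve disjoint sets of triples $(\xi_1,\xi_2,\xi_3)$. By \eqref{transf} and \eqref{Ki}, $\|Uc^0_k\|_{L^4(I)}\lesssim1$. By H\"older's inequality, the term $c^0$ contributes $O(L)$ to the $\frac43$-variation of $\1_Eg$, hence to \eqref{goal}.

Fix $i,l$, and write $f=f^{i,l}$, $K=K_i$, $\delta=2^{-i}$, $D=\delta^{-\kappa/4}$. The factor $b(t)$ is supported on $M\lesssim\delta^{-42}$ lines, and satisfies $\|b\|_*\le\delta$ and $\|b\|_{\ell^\infty}\le\rho$. There are two regimes.
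\begin{enumerate}
\item[(a)] $\delta>R^{-B}$. Then $M\rho^{\kappa_0}\lesssim\delta$. By Lemma \ref{diffuse}, $A_d\lesssim d\delta^{1/2}$ for $d\ge1$ as soon as one of the four arguments is $b(t)$.
\item[(b)] $\delta\le R^{-B}$. Then $R^{1/2}\le D^{1/40}$.
\end{enumerate}
Let $\phi\ge0$ be a Schwartz function of integral $1$, positive on $[-1,1]$, with $\operatorname{supp}\hat\phi\subset[-1,1]$. Put $\phi_D(s)=D\phi(Ds)$, and split $\Q=\Q^{lo}+\Q^{hi}$, where for a fixed triple $h$
$$\Q^{lo}(t;h)=\int\phi_D(s)\,\Q(t+s;h)\,ds,\qquad|\Q^{lo}(t;h)|\le\sum_{0\le d\le D}A_d(h,z).$$

\medskip\noindent\emph{Step 2: small defects.}
Fix $t$, and let $\mathcal C$ be given by Lemma \ref{light} for $g_k=|c_k(t)|$. It does not depend on $i,l$. By disjointness, the terms with $d=0$, summed over $i,l$, are bounded by $A_0(c(t),z)\le L/\tau$. Likewise the terms in $\mathcal C$ sum to at most $1$.

For given $i,l$, the other terms are $O(D^2\delta^{1/2})$ in regime (a). In regime (b) we split $z$ into its $R$ lines and get $O(R^{1/2}D^2\delta^\kappa)$ from Lemma \ref{light}. Both quantities are $O(D^{-1})$. Therefore
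\begin{equation}\label{lo}
\sum_{i,l}|\Q^{lo}(t;f^{i,l}(t))|\lesssim L/\tau,
\end{equation}
which contributes $O(L)$ to \eqref{goal}.

\medskip\noindent\emph{Step 3: large defects.}
Let $\mathcal H_J(f)=\int_J\Q^{hi}(t;f(t))\,dt$. By \eqref{transf} and \eqref{Ki}, $\|U(t+s)f_k(t)\|_{L^4(I)}\lesssim K^2$ for every $s$. H\"older's inequality, and Jensen's inequality in $s$, give
\begin{equation}\label{hi1}
|\mathcal H_J(f)|\le\sup_s\|Uz\|_{L^4(J+s)}\;\mu(J)^{3/4},\qquad\mu(I)^{3/4}\lesssim K^6,
\end{equation}
where $\mu$ is a positive measure independent of $z$.

We next gain a power of $D$. Consider first a constant triple $h=f(t_0)$. Then
$$|\mathcal H_J(h)|\le\int\phi_D(s)\int_{J\triangle(J+s)}|\Q(t;h)|\,dt\,ds .$$
The symmetric difference is covered by $O(1+D|s|)$ intervals $J'$ of length at most $\min(\tau,1/D)$. In regime (b), $\|Uz\|_{L^4(J')}\lesssim D^{-1/40}$ by \eqref{line}. In regime (a), we bound $\1_{J'}$ by a translate of $CD^{-1}\phi_D$, and use \eqref{lines} for $d=0$. With $b=b(t_0)$ this gives
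$$\|Ub\|_{L^4(J')}^4\lesssim D^{-1}\sum_{0\le d\le D}A_d(b,b,b,b)\lesssim D^{-1}K^4 .$$
In both cases \eqref{L} and \eqref{Ki} bound the other factors, so that $|\mathcal H_J(h)|\lesssim LK^3D^{-1/40}$.

Now let $\eta=D^{-1/120}$. Cut $I$ each time some component of $f$ has moved by $\eta$ since the previous cut. By \eqref{Ki} there are $O(K^2\eta^{-2})$ pieces. Replace $f$ on each piece by its initial value. Each component of the error has norm at most $\eta$ at all times, and $V^2$ norm $O(K)$. By \eqref{transf} and H\"older's inequality, this changes $\mathcal H_J$ by $O(LK^6\eta^{1/3})$. Hence
\begin{equation}\label{hi2}
|\mathcal H_J(f)|\lesssim LK^6\big(\eta^{1/3}+\eta^{-2}D^{-1/40}\big)\lesssim LK^6D^{-1/360}.
\end{equation}
For disjoint intervals $J_j\subset I$, we raise \eqref{hi1} to the power $4/3$ and \eqref{hi2} to the power $2/3$, and obtain
$$\Big(\sum_j\sup_z|\mathcal H_{J_j}(f)|^2\Big)^{1/2}\lesssim LK^6D^{-1/1080}=L\,2^{(252\varepsilon-\kappa/4320)i}.$$
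This is summable in $i$, and \eqref{goal} is proved.

\medskip\noindent\emph{Step 4: a single line.}
Let $E$ be a line, so that $R=3$ and $L\lesssim1$. By \eqref{line}, the term $c^0$ contributes $O(|J|^{1/20})$ to the increment over $J$. By \eqref{lo}, the small defects contribute $O(|J|)$. By \eqref{hi1} and \eqref{hi2},
$$|\mathcal H_J(f)|\lesssim K^6\min(|J|^{1/20},D^{-1/360})\le K^6D^{-1/720}|J|^{1/40}.$$
Summing over $i$ gives \eqref{Y1} for $g$.

Finally suppose that $\sup_t\|c_k\|\le\gamma$ for some $k$. By \eqref{transf}, the term $c^0$ is $O(\gamma^{1/3})$, and $|\mathcal H_J(f)|\lesssim K^6\min(\gamma^{1/3},D^{-1/360})$. In Step 2, the terms with $d=0$ and those in $\mathcal C$ are $O(\gamma)$. By \eqref{Alines}, the others are $O(\min(D\gamma,D^{-1}))$ for each $i$. The sum of these bounds tends to $0$ with $\gamma$, by dominated convergence. \qed

\section{Parallelograms with a vertex on a line}
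It remains to prove Theorem \ref{th3}. We fix the sign of the scalar product and write $d=(\xi_1-\xi_4)\cdot(\xi_3-\xi_4)\ne0$. Besides Szemer\'edi--Trotter, we use the theorem of Pach and Sharir \cite{PS}: if $L$ real plane algebraic curves of degree at most $2$ meet pairwise in at most two points, their number of incidences with $P$ points is
\begin{equation}\label{PS}
\lesssim P^{3/5}L^{4/5}+P+L .
\end{equation}

\subsection{Reduction to a family of involutions}
Choose orthonormal coordinates $(x,y)$ in which $\ell=\{y=0\}$. For $\zeta=(p,q)$, define
$$\sigma_\zeta(x,y)=\Big(p+\frac{d-y(q-y)}{x-p},\ q-y\Big)\quad\text{on}\quad\Omega_\zeta=\{x\ne p,\ y(q-y)\ne d\}.$$
This is an involution of $\Omega_\zeta$. If $\xi_k=(x_k,y_k)$, $\xi_4\in\ell$ and $\xi_2=\zeta$, then $y_1+y_3=q$ and $(x_1-p)(x_3-p)+y_1y_3=d$. For an oblique parallelogram $x_1,x_3\ne p$, so that $\xi_1\in\Omega_\zeta$ and $\xi_3=\sigma_\zeta\xi_1$.

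\begin{proposition}\label{exp}
Let $S\subset\R^2\setminus\ell$ and $Z\subset\R^2$, with $\#S\le n$, $\#Z\le a$ and $a\le n\le2a^{7/4}$. The number of pairs $(\xi,\zeta)\in S\times Z$ with $\xi\in\Omega_\zeta$ and $\sigma_\zeta\xi\in S$ is at most $Cna^{1-1/200}$, with $C$ absolute.
\end{proposition}

We postpone the proof to Section \ref{s42} and deduce Theorem \ref{th3}. Let $T$ be the number to be estimated, and $m=n_4$. By symmetry we assume $n_1\le n_3$.

Given $\xi_1,\xi_3$, the point $\xi_4\in\ell$ solves a quadratic equation. Given $\xi_1,\xi_2$, it solves $(\xi_1-\xi_4)\cdot(\xi_2-\xi_1)=d$, which has at most one solution on $\ell$ by obliqueness. The same holds for $\xi_3,\xi_2$. Thus
\begin{equation}\label{T1}
T\le2n_1\min(n_2,n_3).
\end{equation}
Next, a pair $(\xi_4,\xi_1)$ confines $\xi_3$ to a line perpendicular to $w=\xi_1-\xi_4$, and likewise $\xi_2$. Given this line, there are at most $2|d|$ choices of $w$ by \eqref{sides}. Then $w\cdot\xi_4$ is known, which determines $\xi_4$ by obliqueness. So, with $n'=\min(n_2,n_3)$,
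\begin{equation}\label{T2}
T\lesssim|d|\big((mn_1n')^{2/3}+mn_1+n'\big).
\end{equation}

For bounded $m$ the theorem follows from \eqref{point}. Suppose that $m$ is large and that $T\ge|d|m^{-c}(mn_1n_2n_3)^{1/2}$, with $c$ small. Write $x\preceq y$ for $x\le Cm^{Cc}y$, with $C$ absolute. By \eqref{T1}, $mn_3\preceq n_1n_2$ and $mn_2\preceq n_1n_3$. Hence $m\preceq n_1$ and $m\preceq n_2$.

The third term in \eqref{T2} cannot be the largest, since this would give $m\preceq1$. If the first is the largest, then $\max(n_2,n_3)^3\preceq mn_1n'$, so that $n_2,n_3\preceq m$. If the second is the largest, then $n_2n_3\preceq mn_1$. In both cases $n_2\preceq m$ and $n_3\preceq n_1$. Setting $a=\max(m,n_2)$ and $n=\max(a,2n_3)$, we conclude that
\begin{equation}\label{T3}
na\preceq T/|d| .
\end{equation}

Suppose $n>2a^{7/4}$. A pair $(\xi_2,\xi_4)$ confines $\xi_1$ to the circle with center $(\xi_2+\xi_4)/2$ and squared radius $|\xi_2-\xi_4|^2/4-d$. Since $\xi_4\in\ell$, each circle arises at most twice. By \eqref{PS},
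$$T\lesssim n^{3/5}a^{8/5}+n+a^2\lesssim na^{9/10}.$$

Suppose $n\le2a^{7/4}$. If $\xi_1\in\ell$, then $\xi_2-\xi_3$ is parallel to $\ell$, and \eqref{sides} leaves $O(|d|a)$ parallelograms. The same holds if $\xi_3\in\ell$. Proposition \ref{exp}, applied to $S=(S_1\cup S_3)\setminus\ell$ and $Z=S_2$, gives
$$T\lesssim|d|a+na^{1-1/200}.$$

As $n\ge a\ge m$, both bounds contradict \eqref{T3} when $c$ is small and $m$ is large. \qed

\subsection{An expansion estimate}\label{s42}
The proof of Proposition \ref{exp} uses two algebraic lemmas, established in Section \ref{s43}. Given $y,y'\ne0$, consider the couples $\zeta=(p,q)\ne\zeta'=(p',q')$ such that
$$b:=q-y=q'-y'\ne0,\qquad N:=d-yb\ne0,\qquad N':=d-y'b\ne0 .$$
The equation $\sigma_\zeta(x,y)=\sigma_{\zeta'}(x',y')$ reads
\begin{equation}\label{mob}
p+\frac N{x-p}=p'+\frac{N'}{x'-p'},
\end{equation}
and defines a M\"obius transformation $x\mapsto x'$.

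\begin{lemma}\label{mult}
For fixed $y,y'$, each M\"obius transformation comes from at most four such couples.
\end{lemma}

\begin{lemma}\label{curves}
Let $\gamma,\gamma'\subset\C^2$ be irreducible curves of degree at most $\nu$, defined over $\R$, which are not horizontal lines. Then the points $\zeta=(p,q)\in\R^2$ such that $\emptyset\ne\sigma_\zeta(\gamma\cap\Omega_\zeta)\subset\gamma'$ have at most $C_\nu$ distinct coordinates $q$.
\end{lemma}

We may assume that $a$ is large. We call \emph{active} the pairs counted in the proposition, and \emph{rows} the horizontal lines. For $S'\subset S$, let $T(S')$ be the number of active pairs with $\xi\in S'$. Since $\sigma_\zeta$ is an involution, this is also the number of those with $\sigma_\zeta\xi\in S'$. Let $E(S')$ be the number of couples of active pairs $(\xi,\zeta),(\xi',\zeta')$ with $\xi,\xi'\in S'$, $\zeta\ne\zeta'$ and $\sigma_\zeta\xi=\sigma_{\zeta'}\xi'$. By Cauchy--Schwarz,
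$$T(S')^2\le n\big(na+E(S')\big).$$
Put $k=a^{1/100}$. We may therefore delete $S'$ from $S$ whenever $E(S')\lesssim na^2/k$.

\medskip\noindent\emph{Crowded rows.}
Let $k_y$ be the number of points of $S$ in the row of height $y$, and let $S'$ be the part of $S$ in the rows with $k_y>k$. Let $L_h$ be the number of couples in $Z^2$ with $q'-q=h$. For each pair of these rows, we apply \eqref{PS} to the $k_yk_{y'}$ points $(x,x')$ and to the graphs \eqref{mob}. By Lemma \ref{mult},
$$E(S')\lesssim\sum_{y,y'}\Big((k_yk_{y'})^{3/5}L_{y'-y}^{4/5}+k_yk_{y'}+L_{y'-y}\Big).$$
We have $\sum k_yk_{y'}\le n^2$ and $\sum(k_yk_{y'})^{1/2}L_{y'-y}\le na^2$. Since there are at most $n/k$ such rows, $\sum L_{y'-y}\le na^2/k$. By H\"older's inequality,
$$E(S')\lesssim(na^2)^{4/5}n^{2/5}+n^2+na^2/k\lesssim na^2/k .$$
So we may assume that each row contains at most $k$ points of $S$.

Given $\xi$ and $q$, there are now at most $k$ possible images $\sigma_\zeta\xi\in S$, and each allows at most two values of $p$. So the rows containing more than $k^2$ points of $Z$ account for at most $2na/k$ active pairs. We delete these rows from $Z$.

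\medskip\noindent\emph{Points outside rich curves.}
The rational map $\sigma_{\zeta'}\sigma_\zeta$ has bounded degree, and translates $y$ by $q'-q$. If two such maps agree at a point, they have the same translation. If they are distinct, the points where they agree lie on a curve of degree at most $\nu$, an absolute constant. By Lemma \ref{mult} applied to a generic row, each map comes from at most four couples $\zeta\ne\zeta'$.

Put $r=a^{15/16}$. An irreducible complex curve of degree at most $\nu$ will be called \emph{rich} if it contains at least $r$ points of $S$. Let $S'$ be the set of points of $S$ lying on no rich curve. A curve of degree at most $\nu$ contains $O(r)$ points of $S'$. There are at most $a^3k^2$ pairs of couples with the same translation. Applying Cauchy--Schwarz over $(\xi,\xi')$, we get
$$E(S')^2\lesssim n^2\big(E(S')+a^3k^2r\big).$$
Hence $E(S')\lesssim n^2+na^2\,ka^{-1/32}\lesssim na^2/k$.

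\medskip\noindent\emph{Points on rich curves.}
It remains to count the active pairs such that both $\xi$ and $\sigma_\zeta\xi$ lie on rich curves. By B\'ezout's theorem, any $j$ rich curves satisfy $\sum\#(\gamma\cap S)\le n+\nu^2j^2$. Since $n/r^2\le2a^{-1/8}$, this excludes $j=\lceil2n/r\rceil$. So there are $j\lesssim n/r$ rich curves, and $\sum\#(\gamma\cap S)\le2n$. A rich curve has more than $\nu^2$ real points, so it equals its conjugate and is defined over $\R$. It is not a row, because $r>k$.

Fix rich curves $\gamma,\gamma'$. By Lemma \ref{curves}, only $O(k^2)$ points $\zeta\in Z$ map $\gamma$ into $\gamma'$. For any other $\zeta$, B\'ezout's theorem leaves $O(1)$ points $\xi\in\gamma\cap\Omega_\zeta$ with $\sigma_\zeta\xi\in\gamma'$. The number of remaining active pairs is thus
$$\lesssim k^2jn+j^2a\lesssim na\big(k^2a^{-3/16}+a^{-1/8}\big).$$
This proves Proposition \ref{exp}. \qed

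\subsection{The algebraic lemmas}\label{s43}

\begin{proof}[Proof of Lemma \ref{mult}]
Let $h=p-p'$. If $h=0$, then $y\ne y'$, and \eqref{mob} is the affine map $x'-p=(N'/N)(x-p)$. Its slope $(d-y'b)/(d-yb)$ determines $b$, because $d(y-y')\ne0$. The slope is not $1$, so $p$ is the unique fixed point. Thus the couple is unique.

If $h\ne0$, then \eqref{mob} is the hyperbola $(x-\alpha)(x'-\beta)=-\mu$, where
$$\alpha=p-N/h,\qquad\beta=p'+N'/h,\qquad\mu=NN'/h^2\ne0 .$$
Given $\alpha,\beta,\mu$, the numbers $h$ and $b$ satisfy
$$2d-(y+y')b=h^2-(\alpha-\beta)h,\qquad(d-yb)(d-y'b)=\mu h^2 .$$
If $y+y'\ne0$, eliminating $b$ gives a quartic equation for $h$, with leading coefficient $yy'/(y+y')^2\ne0$. If $y+y'=0$, the first equation leaves at most two values of $h$, and the second at most two values of $b$ for each. Finally $h$, $b$ and $\alpha$ determine the couple.
\end{proof}

\begin{proof}[Proof of Lemma \ref{curves}]
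Each such $\sigma_\zeta$ induces an isomorphism between the smooth projective models of $\gamma$ and $\gamma'$, which sends the function $y$ to $q-y$. Let $\Sigma,\Sigma'\subset\C$ be the sets of finite branch values of $y$ on these models. Then $\Sigma'=q-\Sigma$. We may assume that two values of $q$ occur. The finite set $\Sigma$ is then invariant under a nonzero translation, so $\Sigma=\Sigma'=\emptyset$. Since $\C$ is simply connected, $y$ has degree one on both curves. Hence $\gamma$ and $\gamma'$ are graphs $x=f(y)$ and $x=g(y)$ of real rational functions of degree at most $\nu$, and
\begin{equation}\label{fg}
\big(f(q-y)-p\big)\big(g(y)-p\big)=y^2-qy+d .
\end{equation}

We claim that $f$ and $g$ determine $p$. By \eqref{fg}, one of them has a pole at infinity, and by symmetry we may assume that it is $f$. If this pole has order at least two, then $g(\infty)=p+\lim_{y\to\infty}y^2/f(-y)$. Otherwise $f(y)=\alpha y+\beta+o(1)$ with $\alpha$ real and nonzero, and \eqref{fg} gives
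$$g(y)=-\frac y\alpha+p\Big(1+\frac1{\alpha^2}\Big)-\frac\beta{\alpha^2}+o(1).$$
The claim follows in both cases.

Let now $y_0$ be a root of $y^2-qy+d$. The other root is $q-y_0$, and both are nonzero since $d\ne0$. By \eqref{fg}, one of the two roots, say $y_1$, is a zero of $f-p$ or of $g-p$. These functions do not vanish identically, so they have at most $2\nu$ zeros in all. Since $q=y_1+d/y_1$, the lemma is proved.
\end{proof}

\end{document}
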